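\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cay}{Cay}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\DCI}{DCI}
\DeclareMathOperator{\CI}{CI}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}

\title[The $\DCI$-property of $C_p^n\times C_m$]
{The $\boldsymbol{\DCI}$-property of the groups $\boldsymbol{C_p^n\times C_m}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $C_p^n\times C_m$ is a $\DCI$-group whenever the prime $p$ is large enough in terms of $n$ and $m$ is a square-free number coprime to $p$. In particular, the rank of an elementary abelian $\DCI$-group is unbounded. We also prove that $C_p^5\times C_q$ is a $\DCI$-group for all distinct primes $p$ and $q$. In the opposite direction, $C_2^3\times C_{105}$ is not a $\DCI$-group, so the conjecture of Kov\'acs and Muzychuk fails for abelian groups, and $C_p^n$ is not a $\CI$-group if $p\geq 83$ and $n\geq 6\log_2p+5$.
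\\
\\
\textbf{Keywords}: isomorphism, $\DCI$-group, Schur ring.
\\[+0.08in]
\textbf{MSC}: 05C25, 05C60, 20B25.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite abelian group, written additively, and let $S\subseteq G$. The \emph{Cayley digraph} $\cay(G,S)$ has the elements of $G$ as vertices and the pairs $(x,x+s)$, $s\in S$, as arcs. One calls $G$ a \emph{$\DCI$-group} if $\cay(G,S)\cong\cay(G,S')$ happens only when an automorphism of $G$ takes $S$ to $S'$. If this is required only for sets with $S=-S$, then $G$ is called a \emph{$\CI$-group}. Both notions also make sense for non-abelian groups, and both properties pass to subgroups.

The classification problem for these groups comes from \'Ad\'am~\cite{A} and from Babai and Frankl~\cite{BF}; its present state is described by P\'alfy~\cite{Pa}. For abelian groups it has two parts. The first one is to find the largest number $r(p)$ for which $C_p^{r(p)}$ is a $\DCI$-group. Building on the work of Hirasaka and Muzychuk~\cite{HM}, Feng and Kov\'acs~\cite{FK} proved that $r(p)\geq5$, and an example of Nowitz~\cite{Now} gives $r(2)=5$. Upper bounds for all $p$ were found by Muzychuk~\cite{M2}, Spiga~\cite{Sp} and Somlai~\cite{Som}. The last of them is $r(p)<2p+3$, and an improvement to $r(p)<2p+2$ is reported in~\cite{Pa}. Whether $r(p)$ is bounded is asked in \cite[Problem~1]{Pa}.

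The second part concerns direct products. Kov\'acs and Muzychuk~\cite{KM} conjectured that the $\DCI$-property is preserved by direct products of groups of coprime orders. The conjecture has been confirmed for cyclic groups of square-free order~\cite{M1}, and for $C_p^n\times C_q$ when $n=2$~\cite{KM}, $n=3$~\cite{SM} and $n=4$, the last case being due to Kov\'acs and Ryabov~\cite{KR2}. It also holds for $C_2^5\times C_q$~\cite{Ry}, for $C_p^2\times C_q^2$, and for $C_p^2\times C_m$ with $m$ square-free~\cite{KMPRS}. Reductions to Sylow subgroups are given in \cite{Dob} under arithmetic conditions and in \cite{WQYG} for cube-free orders. The non-abelian counterexample $A_4\times C_5$ was recently given by Wu, Qin and Gao~\cite{WQG}. To our knowledge, the abelian case has remained open.

Our first two results extend the theorem of \cite{KR2}.

\begin{theo}\label{main1}
For every $n$ there is a number $p_0(n)$ such that $C_p^n\times C_m$ is a $\DCI$-group for every prime $p\geq p_0(n)$ and every square-free number $m\geq1$ coprime to $p$.
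\end{theo}

\begin{theo}\label{main2}
If $p$ and $q$ are any two distinct primes, then $C_p^5\times C_q$ is a $\DCI$-group.
\end{theo}

The conjecture predicts that $C_p^n\times C_m$ is a $\DCI$-group as soon as $C_p^n$ is. This is false.

\begin{theo}\label{main3}
Let $p$ be a prime and let $m$ be a product of $p+1$ distinct primes, each congruent to $1$ modulo $p$. Then $C_p^{p+1}\times C_m$ is not a $\DCI$-group. In particular, $C_2^3\times C_{3\cdot5\cdot7}$ and $C_3^4\times C_{7\cdot13\cdot19\cdot31}$ are abelian counterexamples to the conjecture of Kov\'acs and Muzychuk.
\end{theo}

\begin{theo}\label{main4}
If $p\geq83$ is a prime and $n\geq6\log_2p+5$, then $C_p^n$ is not a $\CI$-group.
\end{theo}

Thus $r(p)$ tends to infinity, and does so at most logarithmically. Our proof gives no explicit value of $p_0(n)$, which by Theorem~\ref{main4} is at least exponential in $n$. We also leave open whether $C_p^n\times C_q$, with a single prime $q\neq p$, is a $\DCI$-group for all $n\leq r(p)$.

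We work with S-rings, as in \cite{KP,HM,KR2}. An isomorphism between Cayley digraphs over $C_p^n\times C_m$ is first brought to the form $(x,y)\mapsto(f_0(x),a(x)y)$, where $f_0$ commutes with the scalars. For large $p$, the inverse of $f_0$ turns out to be a polynomial of bounded degree in each direction, up to an error which the S-ring does not detect. A lifting to the $p$-adic integers then allows us to replace it by a linear map.

Sections~2 and~3 contain the background on S-rings and $\CI$-S-rings. The above form is obtained in Section~4, the bound on the degree in Section~5, and the lifting in Section~6. The four theorems are proved in Sections~7--9.

\subsection*{Notation.}
Maps are written on the left, and $[g,h]=g^{-1}h^{-1}gh$. For a group $K$, the group generated by all $[g,h]$, $g\in K$, is $[K,h]$. Longer commutators are left-normed.

The translation $x\mapsto x+v$ is denoted by $\tau_v$, and $T_H=\{\tau_v:v\in H\}$.

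The stabilizer of $0$ in a permutation group $\Gamma$ is denoted by $\Gamma_0$.

For $X\subseteq G$, we put $\rad(X)=\{z\in G:X+z=X\}$ and write $\underline{X}$ for the formal sum of the elements of $X$ in the group ring $\Z G$.

For a function $F$ on $G$, we put $\Delta_vF(x)=F(x+v)-F(x)$.

The field of order $p$ is $\F_p$, and $\Z_p$ is the ring of $p$-adic integers.

A map $h$ between $\F_p$-spaces is \emph{homogeneous} if $h(tx)=th(x)$ for all $x$ and all $t\in\F_p$.

\section{S-rings}

The facts recalled here without proof can be found in \cite{Wi,HM,MP}. Throughout, $G$ is a finite abelian group. An \emph{S-ring} over $G$ is a subring $\A$ of $\Z G$ spanned by the elements $\underline{X}$, where $X$ runs over a partition of $G$ which has $\{0\}$ as a class and is preserved by $x\mapsto-x$. The classes are the \emph{basic sets}, and their unions are the \emph{$\A$-sets}. If $X$ is an $\A$-set, then $\langle X\rangle$, $\langle X-X\rangle$ and $\rad(X)$ are \emph{$\A$-subgroups}, that is, subgroups which are $\A$-sets. For $\A$-subgroups $L\leq U$, the S-ring induced on $U/L$ is denoted by $\A_{U/L}$. If all basic sets outside $U$ are unions of $L$-cosets, then $\A$ is the \emph{$U/L$-wreath product}, which is \emph{nontrivial} if $L\neq0$ and $U\neq G$.

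If $T_G\leq\Gamma\leq\sym(G)$, then the orbits of $\Gamma_0$ are the basic sets of an S-ring $V(\Gamma,G)$. Such S-rings are called \emph{schurian}. A subgroup is a $V(\Gamma,G)$-subgroup exactly when its cosets are blocks of $\Gamma$, and we then call it \emph{invariant}.

An \emph{isomorphism} between S-rings $\A$ and $\A'$ over $G$ is a permutation $f$ of $G$ taking the Cayley digraphs of the basic sets of $\A$ to those of $\A'$. If $f(0)=0$, then $\underline{X}\mapsto\underline{f(X)}$ defines a ring isomorphism, and $f$ takes the cosets of an $\A$-subgroup $H$ to the cosets of the $\A'$-subgroup $f(H)$. The permutations preserving $\cay(G,X)$ for every basic set $X$ form the group $\aut(\A)$, and we put $\aut_G(\A)=\aut(\A)\cap\aut(G)$. If the basic sets are the orbits of $\aut_G(\A)$, then $\A$ is \emph{cyclotomic}. If, moreover, no proper subgroup of $\aut_G(\A)$ has the same orbits, then $\A$ is \emph{Cayley minimal}.

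\begin{lemm}\label{mult}
Let $f$ be an isomorphism from $\A$ to $\A'$ with $f(0)=0$, and let $\sigma$ be the multiplication by an integer $r$ coprime to $|G|$. Then $\sigma^{-1}f\sigma\in f\aut(\A)_0$. In particular, $\sigma$ normalizes $\aut(\A)_0$.
\end{lemm}

\begin{proof}
We may take $r$ to be a prime. By Schur's theorem \cite[Theorem~23.9(a)]{Wi}, $\sigma$ permutes the basic sets of $\A$ and of $\A'$. The congruence $\underline{X}^r\equiv\underline{\sigma(X)}\pmod r$ gives $f(\sigma(X))=\sigma(f(X))$ for every basic set $X$, and the lemma follows.
\end{proof}

The next lemma is a version of the decompositions in \cite[Section~6]{EKP} and \cite{SM}.

\begin{lemm}\label{fibres}
Let $\A$ be an S-ring over $G=H\times Q$, where $Q$ has prime order $q$ not dividing $|H|$. Let $H_1$ be the largest $\A$-subgroup of $H$, let $Q_1$ be the least $\A$-subgroup containing $Q$, and let $D=Q_1\cap H$.
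\begin{enumerate}[{\rm (1)}]
\item If $h\in H\setminus H_1$, then $\{h\}\times Q$ lies in one basic set.
\item If $h\in H$ and $0\neq y\in Q$, then $(h+D)\times\{y\}$ lies in one basic set.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $X$ be a basic set. By \cite[Theorem~23.9(b)]{Wi}, the elements $qx$ with $x\in X$ and $x+Q\not\subseteq X$ form an $\A$-set. This set lies in $H$, hence in $H_1$, which proves (1).

We apply (1) to the dual S-ring. Its basic sets are the classes of characters of $G$ which agree on $\A$, and its subgroups are the annihilators of the $\A$-subgroups. The largest of them having order coprime to $q$ is the annihilator of $Q_1$. Thus, if $\chi$ is a character of $H$ which is nontrivial on $D$, then
$$
(\chi\psi)(\underline{X})=\sum_{y\in Q}\psi(y)\chi(\underline{X_y}),\qquad X_y=\{h:(h,y)\in X\},
$$
does not depend on the character $\psi$ of $Q$. So for $y\neq0$ we have $\chi(\underline{X_y})=0$ for all such $\chi$, which means that $X_y+D=X_y$.
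\end{proof}

We shall often use the following facts about a $p$-group $\Gamma$ with $T_V\leq\Gamma\leq\sym(V)$, where $V$ is an $\F_p$-space (see \cite[Section~2]{FK}). The group $\aut(V(\Gamma,V))$ is again a $p$-group. Every chain of invariant subspaces can be refined to a complete flag of invariant subspaces. A vector $z$ is fixed by $\Gamma_0$ if and only if $\tau_z$ is central in $\Gamma$, and this is the case if $z$ spans an invariant subspace. Such a $\tau_z$ permutes the orbits of $\Gamma_0$ and belongs to every regular abelian subgroup of $\Gamma$.

\section{$\CI$-S-rings}

An S-ring $\A$ over $G$ is a \emph{$\CI$-S-ring} if every isomorphism from $\A$ to an S-ring over $G$ belongs to $\aut(G)\aut(\A)$. It is convenient to treat one isomorphism at a time. For $f\in\sym(G)$, put
$$
A_f=\langle T_G,\,f^{-1}T_Gf\rangle\quad\text{and}\quad\A_f=V(A_f,G).
$$
Then $f$ is an isomorphism from $\A_f$ to $\A_{f^{-1}}$. We call $f$ \emph{good} if $f\in\aut(G)\aut(\A_f)$, and we say that $f$ \emph{reduces} to $f'$ if $f'\in\aut(G)f\aut(\A_f)$. For instance, $f$ reduces to $\tau f\tau'$ for all $\tau,\tau'\in T_G$.

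\begin{lemm}\label{good}
If $f$ reduces to $f'$, then every $\A_f$-subgroup is an $\A_{f'}$-subgroup, and $f$ is good whenever $f'$ is. Reduction is transitive. If all permutations of $G$ are good, then $G$ is a $\DCI$-group.
\end{lemm}

\begin{proof}
We have $A_{f'}\leq\aut(\A_f)$, hence $\aut(\A_{f'})\leq\aut(\A_f)$. This gives the first two sentences. If $f$ is an isomorphism from $\cay(G,S)$ to $\cay(G,S')$, then $A_f$ preserves $\cay(G,S)$, and so does $\aut(\A_f)$. Therefore, $f\in\varphi\aut(\A_f)$ with $\varphi\in\aut(G)$ implies $\varphi(S)=S'$.
\end{proof}

The following three known results are needed only for Theorem~\ref{main2}. In all of them $p$ is an odd prime.

\begin{lemm}\label{known}
{\rm (\cite{HM}, \cite[Theorem~1.2]{FK}, \cite[Theorem~7.1 and Remark~3.4]{KR2})}
All schurian S-rings over $C_p^n$, $n\leq5$, and over $C_p^n\times C_q$, $n\leq4$, are $\CI$-S-rings, where $q\neq p$ is a prime.
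\end{lemm}

\begin{lemm}\label{wreath}
{\rm (\cite[Theorem~1.1]{KR1}, \cite[Lemma~4.2]{KR2})}
Suppose that the Sylow subgroups of $G$ are elementary abelian, that $\A$ is a nontrivial $S$-wreath product with $S=U/L$, and that $\A_U$ and $\A_{G/L}$ are $\CI$-S-rings. Then $\A$ is a $\CI$-S-ring in each of the following cases:
\begin{enumerate}[{\rm (1)}]
\item $\aut_U(\A_U)$ induces the whole group $\aut_S(\A_S)$ on $S$;
\item $\A_{G/L}$ is cyclotomic and $\A_S$ is Cayley minimal.
\end{enumerate}
\end{lemm}

\begin{lemm}\label{rank3}
{\rm (\cite[Lemmas~5.2 and~5.3]{KR2}, \cite[Proposition~3.6]{HM})}
Let $V=\F_p^n$ with $n\leq3$, and let $\A=V(\Gamma,V)$ for a $p$-group $\Gamma$. Then $\A$ is cyclotomic. It is Cayley minimal unless $n=3$ and $\aut_V(\A)$ is a full unitriangular group. If $n=3$ and $\aut_V(\A)$ is generated by a unipotent Jordan block of size $3$, then $\aut(\A)=T_V\aut_V(\A)$.
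\end{lemm}

\section{Permutations of $C_p^n\times C_m$}

\begin{lemm}\label{block}
Let $G=H\times Q$, where $Q$ has prime order not dividing $|H|$. Then every $f\in\sym(G)$ reduces to a permutation $f'$ which permutes the $Q$-cosets.
\end{lemm}

\begin{proof}
Assume that $f(0)=0$. Let $H_1,Q_1,D$ and $H_1',Q_1',D'$ be the subgroups of Lemma~\ref{fibres} for $\A_f$ and $\A_{f^{-1}}$, respectively. Then $H_1'=f(H_1)$ and $Q_1'=f(Q_1)$. Write $u\sim v$ if $u$ and $v$ lie in one basic set of $\A_{f^{-1}}$. It is enough to find a map $f'$, taking $Q$-cosets into $Q$-cosets, such that
\begin{equation}\label{eq:sim}
f'(u)-f'(v)\sim f(u)-f(v)\quad\text{for all }u,v\in G.
\end{equation}
Indeed, such a map is injective and lies in $f\aut(\A_f)$.
\medskip

\noindent{\bf Case 1.} $D'\leq H_1'$.
\medskip

By Lemma~\ref{fibres}, the basic sets outside $H_1'$ are unions of $D'$-cosets. Let $\pi_H$ and $\pi_Q$ be the projections of $G$, and put
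$$
f'(h,y)=\big(\pi_Hf(h,0),\,\pi_Qf(h,y)\big).
$$
Since $f(h,y)-f(h,0)\in Q_1'$, the values of $f'-f$ lie in $D'$. This gives Eq.~\eqref{eq:sim} if $u-v\notin H_1$. Otherwise $u=(h,y)$ and $v=(h',y)$ with $h-h'\in H_1$, and $f'(u)-f'(v)=f(h,0)-f(h',0)\sim f(u)-f(v)$.
\medskip

\noindent{\bf Case 2.} There is an element $d\in D'\setminus H_1'$.
\medskip

Fix $0\neq y_0\in Q$. Every $(h,y)\notin H_1'$ satisfies $(h,y)\sim(h,y_0)$. This is Lemma~\ref{fibres}(1) if $h\notin H_1'$, and otherwise $(h,y)\sim(h+d,y)\sim(h+d,y_0)\sim(h,y_0)$. Hence any two elements outside $H_1'$ which are congruent modulo $Q_1'$ lie in one basic set.

Let $C$ be a coset of $H_1+Q_1$. The sets $C\cap H$ and $f(C)\cap H$ consist of equally many cosets of $H_1$ and $H_1'$, respectively, and $Q_1'$ permutes the $H_1'$-cosets in $f(C)$ transitively. So there is a permutation $g$ of $H$ such that $(g(h),0)-f(h,0)$ lies in $Q_1'$ and depends only on $h+H_1$. Put $f'(h,y)=(g(h),y)$. If $u-v\notin H_1$, then the two sides of Eq.~\eqref{eq:sim} are outside $H_1'$ and congruent modulo $Q_1'$. If $u-v\in H_1$, then we argue as in Case~1.
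\end{proof}

From now on in this section, $G=P\times\Z/m\Z$, where $P=\F_p^n$ and $m$ is square-free and coprime to $p$. For a prime $q$ dividing $m$, a subscript $q$ indicates reduction modulo $q$. Let $M$ be the Sylow $p$-subgroup of $(\Z/m\Z)^\times$. For $g\in\sym(P)$ and $b:P\to M$, we denote by $(g,b)$ the permutation $(x,y)\mapsto(g(x),b(x)y)$, and call $b$ its \emph{twist}.

\begin{lemm}\label{normal}
Every permutation of $G$ reduces to a permutation $f=(f_0,a)$ such that $f_0$ is homogeneous, $a(0)=1$, $a(tx)=a(x)$ for all $t\in\F_p^\times$, and $\Gamma=\langle T_P,f^{-1}T_Pf\rangle$ is a $p$-group.
\end{lemm}

\begin{proof}
We keep the name $f$ during the successive reductions. By Lemmas~\ref{block} and~\ref{good}, we may assume that $f$ permutes the cosets of $C_q$ for every prime $q\mid m$. Then the $P$-coordinate of $f(x,y)$ depends only on $x$, and its $C_q$-coordinate depends only on $x$ and $y_q$.

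The kernel of the action of $A_f$ on $G/C_q$ contains $T_{C_q}$ and $f^{-1}T_{C_q}f$. Multiplying $f$ on the right by an element of this kernel, we can put both groups into one Sylow $q$-subgroup of the kernel. They then induce the same group on each $C_q$-coset, so the $C_q$-coordinate of $f$ is affine in $y_q$. The other coordinates are unchanged. Doing this for every $q$, we arrive at
$$
f(x,y)=(f_0(x),\,a(x)y+c(x)).
$$

All elements of $A_f$ now have this form. So by Sylow's theorem in $A_f$, we may also assume that $\Gamma$ is a $p$-group. It permutes the $m^{|P|}$ graphs of functions $P\to\Z/m\Z$, and hence fixes one of them. This graph and its image under $f$ are both preserved by $T_P$, so they are cosets of $P$. After composing $f$ with translations, we have $c=0$ and $f(0)=0$. For $x,x'\in P$ and $z=f_0(x')-f_0(x)$, the element $\tau_{x-x'}f^{-1}\tau_zf$ of $\Gamma$ acts on $\{x\}\times\Z/m\Z$ as the multiplication by $a(x)/a(x')$. Thus $a(x)/a(x')\in M$, and we may assume that $a$ takes its values in $M$.

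Choose a basis $e_1,\ldots,e_n$ of $P$ such that the subspaces $P_i=\langle e_{i+1},\ldots,e_n\rangle$ are invariant under the action of $\Gamma$ on $P$. On $P/P_i$ the translation $\tau_{e_i}$ is central, and hence is induced by an element of $f^{-1}T_Pf$. Thus $f_0(x+e_i)\equiv f_0(x)+f_0(e_i)$ modulo $f_0(P_i)$. Composing $f$ with the linear map $f_0(e_i)\mapsto e_i$, we bring it into the $p$-group
$$
W=\big\{(g,b):\ g(x)_i-x_i\text{ depends only on }x_1,\ldots,x_{i-1}\text{ for each }i\big\}.
$$

The maps $\sigma_t(x,y)=(tx,y)$, $t\in\F_p^\times$, form a group of order $p-1$ which normalizes $W$. By Lemma~\ref{mult}, it acts by conjugation on the $p$-group $J=W\cap\aut(\A_f)_0$ and on the coset $fJ$. By Glauberman's lemma \cite[Lemma~3.24]{Is}, it fixes an element of this coset. We take this element as the new $f$ and divide its twist by $a(0)$. Since $f\in W$, the new group $\Gamma$ is a $p$-group.
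\end{proof}

\begin{lemm}\label{props}
Let $f$ and $\Gamma$ be as in Lemma~\ref{normal}, and consider the action of $\Gamma$ on $P$. There are invariant subspaces $B_q\leq P$, one for each prime $q\mid m$, such that the following hold.
\begin{enumerate}[{\rm (1)}]
\item If $b$ is the twist of $f$ or of an element of $\Gamma$, then $b_q$ is constant on the cosets of $B_q$.
\item If $x\notin B_q$, then the basic set of $\A_f$ containing $(x,y)$ does not depend on $y_q$.
\item If $U\leq P$ is invariant and $\dim P/U\leq2$, then $\Gamma$ acts on $P/U$ by translations.
\end{enumerate}
\end{lemm}

\begin{proof}
The largest $\A_f$-subgroup of order coprime to $q$ has the form $B_q\times C_{m/q}$. Both $f$ and the elements of $\Gamma$ take its cosets to cosets of a subgroup of order coprime to $q$. This gives (1), and (2) is Lemma~\ref{fibres}(1). In (3) we may assume that $P/U$ has a basis $e,z$ with $\tau_z$ central on $P/U$. As in the previous proof, $f_0(te+sz)\equiv f_0(te)+sf_0(z)$ modulo $f_0(U)$. Since $f_0$ is homogeneous, it induces a linear map on $P/U$.
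\end{proof}

\section{$p$-S-rings}

In this section $V$ is a finite $\F_p$-space, $T=T_V$, and $\Gamma$ is a $p$-group with $T\leq\Gamma\leq\sym(V)$. For $K\leq\Gamma$, let $N(K)$ be the span of all vectors $g(x)-x$ with $g\in K$ and $x\in V$. Note that if $T$ normalizes $K$, then $[KT,\tau_w]=[K,\tau_w]$ is a subgroup of $K$ normalized by $T$.

\begin{lemm}\label{split}
Let $X$ be an orbit of $\Gamma_0$, let $w\in X$ and $N=\langle X-X\rangle$. Then $[\Gamma,\tau_w]$ acts trivially on $V/N$. If $X\neq w+N$, then the stabilizer of $0$ in $T[\Gamma,\tau_w]$ is not transitive on $X$.
\end{lemm}

\begin{proof}
The first statement holds because $\Gamma_0$ fixes the coset $w+N$. Let $X\neq w+N$. Factoring out a maximal invariant subspace $R\leq N$ with $X+R\neq w+N$, we may assume that $X+Z=w+N$ for every nonzero invariant subspace $Z\leq N$. In particular, $\rad(X)=0$. Fix such a $Z$ of dimension $1$. Then $X$ meets each $Z$-coset in $w+N$ exactly once. As $|X|>1$, we have $N\neq Z$, so there is $u\in N\setminus Z$ such that $Z+\langle u\rangle$ is invariant. Define $\mu:X\to Z$ and, for $g\in\Gamma$, $\beta_g:V\to Z$ by
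$$
d+u+\mu(d)\in X,\qquad g(x+u)=g(x)+u+\beta_g(x).
$$
Since $T_Z$ is central, $\beta_g$ is constant on the $Z$-cosets and $\beta_{gh}=\beta_g\circ h+\beta_h$.

Let $y-x=d\in X$. Applying $g$ to the arcs $(x,\,y+u+\mu(d))$ and $(x-u-\mu(d),\,y)$ of $\cay(V,X)$, we find that
\begin{equation}\label{eq:mu}
\mu(g(y)-g(x))-\mu(d)=\beta_g(y)=\beta_g(x-u).
\end{equation}
As $X+Z=w+N$, it follows that $\beta_g$ is constant on the cosets of $\langle w\rangle+N$. Let $c=[g,\tau_w]$. Then $gc=\tau_w^{-1}g\tau_w$, so $\beta_g=\beta_{gc}=\beta_g\circ c+\beta_c=\beta_g+\beta_c$. Hence $\beta_h=0$ for all $h\in T[\Gamma,\tau_w]$. If the stabilizer of $0$ in this group were transitive on $X$, then $\mu$ would be constant by Eq.~\eqref{eq:mu}, and $u+\mu(w)$ would be a nonzero element of $\rad(X)$.
\end{proof}

\begin{lemm}\label{descent}
Let $K\leq\Gamma$ be normalized by $T$, and suppose that $w+N(K)$ is not contained in an orbit of $\Gamma_0$. Then, for some $j\geq1$, the group $K'=[K,\tau_w,\ldots,\tau_w]$ with $j$ entries $\tau_w$ satisfies $\dim N(K')\leq\dim N(K)-j$.
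\end{lemm}

\begin{proof}
Put $K^0=K$ and $K^{i+1}=[K^i,\tau_w]$, and let $X_i$ be the orbit of $w$ under $(TK^i)_0$. These sets form a decreasing chain, their sizes are powers of $p$, and $X_0$ is a proper subset of $w+N(K)$. Take the least $i$ with $X_{i+1}=X_i$. By Lemma~\ref{split}, applied to $TK^i$, we have $X_i=w+N$ for a subspace $N\geq N(K^{i+1})$. Since $|N|\leq p^{-i}|X_0|\leq p^{-i-1}|N(K)|$, we can take $j=i+1$.
\end{proof}

We call a permutation $g$ of $V$ \emph{$k$-polynomial} if, for every $x\in V$, the $k$th difference of the sequence $t\mapsto g^t(x)$ is zero. For $k\leq p$ this means that $g^t(x)$ is a polynomial in $t$ of degree less than $k$. The next lemma will be applied to sections similar to $\langle X\rangle/\rad(X)$, which play a central role for S-rings over cyclic groups~\cite{EP}.

\begin{lemm}\label{poly}
For every $n$ there are positive integers $k(n)$ and $p_1(n)$ with the following property. Let $\dim V\leq n$, $p\geq p_1(n)$ and $T\leq\Lambda\unlhd\Gamma$. Suppose that an orbit $X$ of $\Gamma_0$ spans $V$, and that the radicals of the $\Lambda_0$-orbits contained in $X$ have trivial intersection. Then all elements of $\Lambda$ are $k(n)$-polynomial.
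\end{lemm}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $\dim V=n$, fix a complete invariant flag $V=V_0>\cdots>V_n=0$, and put $Z=V_{n-1}$. Let $k=k(n-1)$, and assume that $p\geq p_1(n-1)$ and $p-1>2^nk$.
\medskip

\noindent{\bf Step 1.} \emph{A nonzero linear form $u$ with $u(Z)=0$ vanishes on fewer than $2^{-n}|X|$ elements of $X$.}
\medskip

The fibres of the projection of $X$ to $V/Z$ have equal size. Let $R=\rad(X+Z)$. If $u(R)\neq0$, then $u$ vanishes on exactly $|X|/p$ elements. Let $u(R)=0$. The image of $X$ spans $V/R$ and has trivial radical, so by induction all elements of $\Gamma$ are $k$-polynomial on $V/R$. Fix $w\in X$ with $u(w)\neq0$. For each $g\in\Gamma_0$, we have $u(g^t(w))=0$ for fewer than $k$ values $t\in\{1,\ldots,p-1\}$. On the other hand, for every $t$ in this range, $g\mapsto g^t$ is a permutation of $\Gamma_0$, so $g^t(w)$ runs uniformly over $X$. Thus $u$ vanishes on fewer than $k|X|/(p-1)$ elements.
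\medskip

\noindent{\bf Step 2.} \emph{If $0\neq N\leq V$, then $V$ is spanned by $Z$ and the vectors $w\in X$ for which $w+N$ is not contained in an orbit of $\Lambda_0$.}
\medskip

For $z\in V$, put $\varepsilon(z)=\sum_Y|Y\setminus(Y+z)|$, where $Y$ runs over the $\Lambda_0$-orbits in $X$. This is the number of $w\in X$ such that the pairs $(0,w)$ and $(z,w)$ lie in different $\Lambda$-orbits. Hence $\varepsilon$ is constant on the orbits of $\Gamma_0$. Also, $\varepsilon(z'-z)\leq\varepsilon(z)+\varepsilon(z')$ by the triangle inequality for symmetric differences.

Suppose that $z\neq0$ is fixed by $\Gamma_0$. Then $Y+z$ is a $\Lambda_0$-orbit for each $Y$. As $\Gamma_0$ permutes the sets $Y$ transitively, $Y+z=Y$ holds for all of them or for none. The former is excluded, so $\varepsilon(z)=|X|$. If $z\in V_i$ is moved by some $g\in\Gamma_0$, then $0\neq g(z)-z\in V_{i+1}$ and $\varepsilon(g(z)-z)\leq2\varepsilon(z)$. Therefore, $\varepsilon(z)\geq2^{-n}|X|$ for every $z\neq0$. Taking $z\in N$, we see that there are at least $2^{-n}|X|$ vectors $w$ of the required kind, and Step~1 applies.
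\medskip

\noindent{\bf Step 3.} \emph{The number $\log_p|\Lambda|$ is bounded in terms of $n$.}
\medskip

Let $K\leq\Lambda$ be normalized by $T$. An element $g\in K$ which is trivial on $V/V_{i-1}$ acts on $V/V_i$ as $x\mapsto x+F(x)$, where $F:V/V_{i-1}\to V_{i-1}/V_i$. These functions $F$ form a translation invariant space $\M_i(K)$, and $|K|=\prod_i|\M_i(K)|$. The function belonging to $[g,\tau_w]$ is $\Delta_wF$.

Let $I$ be the augmentation ideal of $\F_pT$. We show by induction on $d=\dim N(K)$ that $I^{n^2d}$ annihilates $\M_i(K)$. This is clear if $d=0$. If $d>0$, then choose a basis $w_1,\ldots,w_n$ of $V$ among the vectors given by Step~2 for $N=N(K)$. If $w_l\in Z$, then $\Delta_{w_l}\M_i(K)=0$. Otherwise Lemma~\ref{descent}, applied to $\Lambda$, gives $\Delta_{w_l}^n\M_i(K)\subseteq\M_i(K')$ with $\dim N(K')<d$. The claim follows, because $I^{n^2}$ lies in the ideal generated by the operators $\Delta_{w_l}^n$. In particular, $\M_i(\Lambda)$ is annihilated by $I^{n^3}$, and so its dimension is at most $n^{3n}$.
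\medskip

\noindent{\bf Step 4.} \emph{Conclusion.}
\medskip

By Step~3, there is a chain $T=\Lambda^0\lhd\Lambda^1\lhd\cdots\lhd\Lambda^s=\Lambda$ with $s$ bounded in terms of $n$. The elements of $T$ are $2$-polynomial. Suppose that those of $\Lambda^j$ are $c$-polynomial, and let $h\in\Lambda^{j+1}$. Since $h(x+tv)=(h\tau_vh^{-1})^t(h(x))$, we have $\Delta_v^ch=0$ for all $v\in V$. Hence the functions $u\circ h$, where $u$ is a linear form and $h\in\Lambda^{j+1}$, span a space of dimension at most $c^n$. The $p$-group $\Lambda^{j+1}$ acts unipotently on this space, so its elements are $c^n$-polynomial. After $s$ steps we obtain the required bound.
\end{proof}

\section{Homogeneous maps}

\begin{lemm}\label{lift}
Let $\mathcal{R}$ be a finitely generated commutative ring and $\mathcal{N}$ a finitely generated module over $\mathcal{R}[\xi_1,\ldots,\xi_n]$. For all but finitely many primes $p$, every homomorphism $\mathcal{R}\to\F_p$ lifts to a homomorphism $\mathcal{R}\to\Z_p$ for which $\mathcal{N}\otimes_{\mathcal{R}}\Z_p$ is a free $\Z_p$-module.
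\end{lemm}

\begin{proof}
Let $\mathfrak{p}$ be a prime ideal of $\mathcal{R}$. By generic freeness \cite[Theorem~14.4]{Ei}, there is $s\notin\mathfrak{p}$ such that $\mathcal{N}\otimes\mathcal{R}'$ is free over $\mathcal{R}'=(\mathcal{R}/\mathfrak{p})[s^{-1}]$. If $\mathcal{R}/\mathfrak{p}$ has characteristic $0$, then by generic smoothness we can also arrange that $\mathcal{R}'$ is smooth over $\Z$. By Noetherian induction, there are finitely many such rings $\mathcal{R}'$ with the property that every homomorphism from $\mathcal{R}$ to a field factors through one of them. Exclude the primes which occur as their characteristics. A homomorphism to $\F_p$ then factors through a smooth $\mathcal{R}'$, and it lifts to $\mathcal{R}'\to\Z_p$ by Hensel's lemma.
\end{proof}

\begin{lemm}\label{linear}
For all positive integers $n$ and $k$ there is a number $p_2(n,k)$ with the following property. Let $p\geq p_2(n,k)$ and let $h:\F_p^n\to\F_p^n$ be homogeneous. Then there is a linear map $\psi:\F_p^n\to\F_p^n$ such that, for every $v$, the vector $\psi(v)-h(v)$ lies in the span of the values of $\Delta_v^kh$.
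\end{lemm}

\begin{proof}
We may assume that $2\leq k\leq p$. We have to solve the linear equations $\ell(\psi(v))=\ell(h(v))$, where $(\ell,v)$ runs over the pairs of a linear form and a vector with $\Delta_v^k(\ell\circ h)=0$. If the system is inconsistent, then so is a subsystem of at most $r=n^2+1$ equations. Hence it suffices to prove the following implication for any $r$ such pairs:
\begin{equation}\label{eq:rel}
\sum_{i=1}^r\ell_i\otimes v_i=0\quad\Longrightarrow\quad\sum_{i=1}^r\ell_i(h(v_i))=0.
\end{equation}

Let $\mathcal{R}$ be the ring generated by the coordinates of $2r$ indeterminate vectors $\ell_i,v_i$ of length $n$, subject to the relations $\sum\ell_i\otimes v_i=0$. Let $\mathcal{N}$ be the quotient of $\mathcal{R}[\xi_1,\ldots,\xi_n]^n$ by the submodule generated by the elements $(v_i\cdot\xi)^k\ell_i$. It is graded by the degree in $\xi$, and it depends only on $n$ and $k$. By Lemma~\ref{lift}, if $p$ is large, then the given pairs lift to vectors $\tilde\ell_i,\tilde v_i\in\Z_p^n$ such that $\sum\tilde\ell_i\otimes\tilde v_i=0$ and $\mathcal{N}\otimes\Z_p$ is free. Let $\rho$ be the rank of the part of $\mathcal{N}\otimes\Z_p$ of degree less than $np$.

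Put $O=\Z_p[z_1,\ldots,z_n]/(z_1,\ldots,z_n)^{np}$ and, using the binomial series, put
$$
D_i=\prod_{j=1}^n(1+z_j)^{\tilde v_{ij}}-1\in O,\qquad\mathcal{E}=O^n\Big/\sum_iOD_i^k\tilde\ell_i.
$$
The linear term of $D_i$ is $\tilde v_i\cdot z$. So the graded module associated with the $(z_1,\ldots,z_n)$-adic filtration of $\mathcal{E}$ is a quotient of the above part of $\mathcal{N}\otimes\Z_p$. Hence $\mathcal{E}$ is generated by $\rho$ elements over $\Z_p$. In $O\otimes\Q_p$ we can use the coordinates $\xi_j=\log(1+z_j)$. There $\log(1+D_i)=\tilde v_i\cdot\xi$, and $D_i$ is a unit multiple of $\tilde v_i\cdot\xi$. Thus $\mathcal{E}\otimes\Q_p$ has dimension $\rho$, and consequently $\mathcal{E}$ is torsion-free. Now consider
$$
\eta=\sum_{i=1}^r\sum_{j=1}^{k-1}\frac{(-1)^{j-1}}{j}D_i^j\,\tilde\ell_i\in\mathcal{E}.
$$
Its image in $\mathcal{E}\otimes\Q_p$ is $\sum_i(\tilde v_i\cdot\xi)\tilde\ell_i=0$. Therefore, $\eta=0$.

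The functions $\F_p^n\to\F_p$ form an $O$-module, in which $z_j$ acts as the difference operator along the $j$th standard basis vector, and so $D_i$ acts as $\Delta_{v_i}$. The $O$-linear map taking the standard basis of $O^n$ to the coordinate functions of $h$ factors through $\mathcal{E}$. Applying it to $\eta$, we obtain
$$
\sum_{i=1}^r\sum_{j=1}^{k-1}\frac{(-1)^{j-1}}{j}\Delta_{v_i}^j(\ell_i\circ h)=0.
$$
Since $h$ is homogeneous, $\Delta_vh(0)=h(v)$ and $\Delta_v^jh(0)=0$ for $j\geq2$. Evaluation at $0$ gives Eq.~\eqref{eq:rel}.
\end{proof}

\section{Proof of Theorem~\ref{main1}}

Put $k=k(n)$ and $p_0(n)=\max\{p_1(n),p_2(n,k)\}$. By Lemma~\ref{good}, it is enough to show that a permutation $f=(f_0,a)$ as in Lemma~\ref{normal} is good. Let $h=f_0^{-1}$, and write $\sim$ for the relation of lying in one basic set of $\A_f$.

Fix $v\in P$. Let $w=h(v)$, let $X$ be the $\Gamma_0$-orbit of $w$ in $P$, and let $E=\langle X\rangle$. Let $\Pi$ be the set of primes $q\mid m$ with $w\in B_q$. Since the subspaces $B_q$ are invariant, $E\leq B_q$ for $q\in\Pi$, and $X\cap B_q=\emptyset$ for the other primes $q\mid m$. By Lemma~\ref{props}(1), the map sending $(g,b)$ to $(b_q(0))_{q\in\Pi}$ is a homomorphism on the setwise stabilizer $\Gamma_E$ of $E$. Its kernel $\Lambda$ contains $T_E$. Let $R_v$ be the intersection of the radicals of the $\Lambda_0$-orbits in $X$. The group $\Gamma_E$ permutes the Cayley digraphs over $E$ of these orbits, so the cosets of $R_v$ in $E$ are blocks of $\Gamma_E$. By Lemma~\ref{poly}, the elements of $\Lambda$ are $k$-polynomial on $E/R_v$.

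Let $g=f^{-1}\tau_vf$. It takes $0$ to $w$ and commutes with the group $f^{-1}T_Pf$, which is transitive on $P$. Hence it moves every point of $P$ by an element of $X$. Its twist at $x$ is $a(x)/a(g(x))$, which is trivial modulo each $q\in\Pi$. Thus $\tau_{h(x)}^{-1}g\tau_{h(x)}\in\Lambda$ for every $x\in P$. The $t$th power of this element takes $0$ to $h(x+tv)-h(x)$. We conclude that all values of $\Delta_v^kh$ lie in $R_v$.

By Lemma~\ref{linear}, there is a linear map $\psi$ of $P$ with $\psi(v)\in h(v)+R_v$ for all $v$. In the above notation, $\psi(v)$ and $w$ lie in one $\Lambda_0$-orbit, and $a_q(w)=1$ for $q\in\Pi$. Using Lemma~\ref{props}(2) for the primes outside $\Pi$, we obtain
$$
(\psi(v),y)\sim(w,y)\sim(w,a(w)^{-1}y)=f^{-1}(v,y)
$$
for all $(v,y)\in G$. So the endomorphism $\varphi=\psi\times\id$ of $G$ maps $f(Y)$ into $Y$ for every basic set $Y$ of $\A_f$. As $\{0\}$ is a basic set, $\varphi$ is an automorphism, and $\varphi f\in\aut(\A_f)$. Thus $f$ is good. \qed

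\section{Proof of Theorem~\ref{main2}}

The case $p=2$ is the main result of \cite{Ry}, so let $p$ be odd. Let $G=P\times Q$ with $P=\F_p^5$ and $Q=\Z/q\Z$, and let $f=(f_0,a)$ and $\Gamma$ be as in Lemma~\ref{normal}. We have to show that $f$ is good. Put $\A=\A_f$ and $B=B_q$. We identify $\A_{G/Q}$ with the S-ring $\B$ defined by the action of $\Gamma$ on $P$, and denote by $X_w$ the basic set of $\B$ containing $w$. By Lemma~\ref{props}(2), the basic sets of $\A$ outside $B\times Q$ are the sets $X_w\times Q$ with $w\notin B$.

By Lemma~\ref{known}, every permutation $g$ of $P$ is good, and hence so is the permutation $g\times\id$ of $G$. This settles the case $B=P$, where $a=1$. The remaining cases are covered by Lemmas~\ref{small} and~\ref{hyper}.

\begin{lemm}\label{small}
If $\dim B\leq3$, then $\A$ is a $\CI$-S-ring, and so $f$ is good.
\end{lemm}

\begin{proof}
The stabilizer $\Gamma_B$ of $B$ acts on $B\times Q$ by $(x,y)\mapsto(g(x),\chi(g)y)$ for a homomorphism $\chi:\Gamma_B\to M$. The group $A_f$ is the product of $\Gamma$ and a normal subgroup consisting of maps $(x,y)\mapsto(x,y+c(x))$ with $c$ constant on the $B$-cosets. So the basic sets of $\A$ in $B\times Q$ are orbits of $\Gamma_0$.

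Let $\B_1$ be the S-ring over $B$ defined by $\ker\chi$, let $H_1=\aut_B(\B_1)$, and let $H\leq\aut_B(\B_B)$ be the group induced on $B$ by $\aut_{B\times Q}(\A_{B\times Q})$. For a basic set $Y$ of $\A_{B\times Q}$, all sets $\{x:(x,y)\in Y\}$ are $\B_1$-sets. Hence $H_1\leq H$. Each $g\in\Gamma_0$ induces an isomorphism from $\B_1$ to itself. By Lemma~\ref{known}, this isomorphism lies in $\psi\aut(\B_1)$ for a linear map $\psi$. Then $(x,y)\mapsto(\psi(x),\chi(g)y)$ preserves every $Y$, so $\psi\in H$. Thus the group induced by $\Gamma_B$ on $B$ is contained in $T_BH\aut(\B_1)$. Since $\B_1$ is cyclotomic by Lemma~\ref{rank3}, it also follows that the orbits of $H$ are the basic sets of $\B_B$.

If $H=\aut_B(\B_B)$, then Lemma~\ref{wreath}(1) applies to the section $(B\times Q)/Q$. So assume otherwise. By Lemma~\ref{rank3}, $B$ has a basis $e_3,e_4,e_5$ in which $\aut_B(\B_B)$ is the full unitriangular group. Its proper subgroup $H$ has the same orbits. Hence $|H|=p^2$ and, for some $\kappa\neq0$, the group $H$ consists of the maps
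$$
e_3\mapsto e_3+se_4+te_5,\quad e_4\mapsto e_4+\kappa se_5,\quad e_5\mapsto e_5\qquad(s,t\in\F_p).
$$
Moreover, $H_1\neq H$, for otherwise $\B_1=\B_B$ and $H_1=\aut_B(\B_B)$. So either $H_1$ is generated by a Jordan block of size $3$, and then $\aut(\B_1)=T_BH_1$, or $s=0$ for all elements of $H_1$. In both cases, every $g\in T_BH\aut(\B_1)$ satisfies
\begin{equation}\label{eq:slope}
g(x+e_3)-g(x)\in e_3+se_4+\langle e_5\rangle,\qquad g(x+e_4)-g(x)=e_4+\kappa se_5
\end{equation}
for all $x\in B$, with $s$ independent of $x$. Consequently, every $g\in\Gamma$ satisfies Eq.~\eqref{eq:slope} on $P$, where now $s=s_g(x)$ is constant on the $B$-cosets.

Let $B'\geq B$ be the subspace of common periods of the functions $s_g$, $g\in\Gamma$. It is invariant by Lemma~\ref{props}(3). Suppose that $B'=P$. Then $g\mapsto s_g$ is a homomorphism $\Gamma\to\F_p$. It is unchanged under conjugation by $\sigma_{-1}$, which inverts all elements of $T_P$ and of $f^{-1}T_Pf$. So it is trivial and $\Gamma_0$ fixes $e_4$, a contradiction. Thus $B'<P$.

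Let $w\notin B'$, and choose $g$ and $x$ with $s_g(x+w)\neq s_g(x)$. By Eq.~\eqref{eq:slope}, the elements $g(x+w+z)-g(x+z)$ of $X_w$, where $z\in\langle e_3,e_4\rangle$, fill a coset of the invariant subspace $L=\langle e_4,e_5\rangle$. Hence $L\leq\rad(X_w)$, and $\A$ is the nontrivial $(B'\times Q)/(L\times Q)$-wreath product. As $\dim P/L=3$ and $\dim B'/L\leq2$, Lemmas~\ref{known}, \ref{rank3} and~\ref{wreath}(2) finish the proof.
\end{proof}

From now on $\dim B=4$. By Lemma~\ref{known}, after composing $f$ with a linear map of $P$, we may assume that $f_0$ lies in the $p$-group $\aut(\B)$. This does not change $\Gamma$. Let $U$ be the sum of all subspaces $\langle X_w-X_w\rangle$, that is, the least invariant subspace such that $\Gamma$ acts on $P/U$ by translations. By Lemma~\ref{props}(3), $U\leq B$ and $\dim U\leq3$. Let $K$ be the kernel of the action of $\aut(\B)$ on $P/U$. Then $f_0\in K$, $N(K)=U$ and $T_PK=\aut(\B)$. Finally, put
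$$
L=\bigcap_{w\notin B}\rad(X_w)\leq U.
$$

\begin{lemm}\label{comm}
There are $w_1,\ldots,w_j\in P\setminus B$, where $1\leq j\leq p-1$, such that the group $[K,\tau_{w_1},\ldots,\tau_{w_j}]$ acts trivially on $P/L$.
\end{lemm}

\begin{proof}
For every subspace $N\not\leq L$ there is $w\notin B$ with $w+N\not\subseteq X_w$. So a repeated application of Lemma~\ref{descent} to $P/L$ gives a sequence with the required property and $j\leq\dim U/L$. If $j=0$, we append any $w_1\notin B$. This proves the lemma unless $p=3$, $\dim U=3$ and $L=0$. In that case we find $w\notin B$ with $[K,\tau_w,\tau_w]=1$.

Let $U'<U$ be an invariant subspace of dimension $2$. Modulo $U'$, the map $f_0-\id$ is a homogeneous function $F:P/U\to U/U'$ of two variables. It is not linear, by the minimality of $U$. Hence $\Delta_wF\neq0$ for all $w\notin U$, and $\Delta_w^2F=0$ cannot hold for two vectors $w$ which are independent modulo $U$. As $U'$ is arbitrary, the first of these facts shows that $\langle X_w-X_w\rangle=U$ for all $w\notin U$.

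Consider the vectors $w\notin B$ with $X_w\neq w+U$; they exist since $L=0$. For each of them, $X_w$ has size $3$ or $9$ and is not a coset, so $R=\rad(X_w)$ has order at most $3$. If $|X_w|=3|R|$, then Lemma~\ref{split}, applied to $P/R$, shows that
\begin{equation}\label{eq:two}
[K,\tau_w,\tau_w]\text{ acts trivially on }P/R.
\end{equation}
Suppose that $R\neq0$ for all these $w$. Since $L=0$, two of them, $w$ and $w'$, have different radicals $R$ and $R'$. The three basic sets $X_w+z$, $z\in R'$, cover $w+U$ and have radical $R$. So $w$ and $w'$ are independent modulo $U$. But Eq.~\eqref{eq:two} gives $\Delta_w^2F=\Delta_{w'}^2F=0$ for $U'=R+R'$, a contradiction. Therefore, we can fix $w$ with $R=0$, and by Eq.~\eqref{eq:two} we may assume that $|X_w|=9$.

Write $U=\F_3^2\times Z$ in coordinates adapted to an invariant flag, where $Z$ is its member of order $3$. Then $X_w=\{w+(\xi,\lambda(\xi)):\xi\in\F_3^2\}$ for a function $\lambda$. For $g\in K$ and $x\in P$, we have
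$$
g(x+(\xi,z))=x+(g_x(\xi),\,z+\phi_x(\xi)),
$$
where $g_x$ adds a constant to $\xi_1$ and a function of $\xi_1$ to $\xi_2$. Since $g$ preserves $\cay(P,X_w)$,
\begin{equation}\label{eq:lambda}
\lambda\big(g_{x+w}(\eta)-g_x(\xi)\big)-\lambda(\eta-\xi)=\phi_{x+w}(\eta)-\phi_x(\xi).
\end{equation}
For fixed $x$, the group $K$ is transitive on the pairs $(\xi,\eta)$.

We claim that $\lambda$ has degree at most $2$. Let $\mu=\Delta_{(0,1)}\lambda$. Taking differences of Eq.~\eqref{eq:lambda} in $\eta_2$, and separately in $\xi_2$, we see that $\mu(g_{x+w}(\eta)-g_x(\xi))-\mu(\eta-\xi)$ depends neither on $\xi$ nor on $\eta$. Denote it by $\beta$. By transitivity, $\Delta_{(0,1)}\mu$ is a constant $c$. As $R=0$, the function $\mu$ is not constant, so we can choose $g$ with $\beta\neq0$. In particular, $\mu$ is surjective. If $c=0$, then $\mu$ is a permutation of $\F_3$ applied to $\xi_1$, and so it is affine. If $c\neq0$, then $\lambda=\mu(\mu-c)/(2c)+\nu(\xi_1)$, where $\nu$ has degree at most $2$. The left side of Eq.~\eqref{eq:lambda} is then $(\beta/c)\mu(\eta-\xi)$ plus an affine function. So $\mu(\eta-\xi)$ is the sum of a function of $\eta$ and a function of $\xi$, and again $\mu$ is affine. The claim follows.

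The polar form $\omega$ of the quadratic part of $\lambda$ is nondegenerate because $R=0$. Let $g\in K$ be arbitrary and put $J_x=g_x-g_x(0)$. By Eq.~\eqref{eq:lambda}, $\omega(J_{x+w}(\eta),J_x(\xi))=\omega(\eta,\xi)$. So $J_x$ is linear, and $J_{x+w}$ is the inverse of its adjoint. Hence $J_{x+2w}=J_x$, and so $J_{x+w}=J_x$. Being a unipotent isometry of a nondegenerate quadratic plane, $J_x$ is trivial. Now put $\delta(x)=g_{x+w}(0)-g_x(0)$. By Eq.~\eqref{eq:lambda}, both $\phi_x$ and $\phi_{x+w}$ are affine with linear part $\omega(\,\cdot\,,\delta(x))$. Thus $\delta(x+w)=\delta(x)$, which means that $[g,\tau_w]$ commutes with $\tau_w$ on $P/Z$. Since $X_w\cap(w+Z)=\{w\}$, they commute on $P$ as well.
\end{proof}

\begin{lemm}\label{hyper}
If $\dim B=4$, then $f$ is good.
\end{lemm}

\begin{proof}
By Lemmas~\ref{normal} and~\ref{props}(1), $a=1$ on $B$, and $a$ takes a constant value $\alpha$ outside $B$. We may assume that $\alpha\neq1$. With the vectors of Lemma~\ref{comm}, put $g=[f,\tau_{w_1},\ldots,\tau_{w_j}]$. Then $g\in\Gamma$, and $g$ acts trivially on $P/L$. If $\langle\alpha\rangle$ is written additively, then the twist of $g$ is the function $\Delta_{w_1}\cdots\Delta_{w_j}a$ on $P/B\cong\F_p$. Modulo the maximal subgroup of $\langle\alpha\rangle$, the function $a$ is a polynomial of degree $p-1\geq j$. Hence some value of the twist of $g$ generates $\langle\alpha\rangle$.

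Let $g'$ agree with $g$ on a coset of $B\times Q$ where this value is taken, and let it fix all other points. All basic sets of $\A$ outside $B\times Q$ are unions of $(L\times Q)$-cosets, so $g'\in\aut(\A)$. A suitable product $h$ of $T_P$-conjugates of $g'$ has twist $a^{-1}$. Then $f$ reduces to $fh$, which has trivial twist and is therefore good.
\end{proof}

This completes the proof of Theorem~\ref{main2}.

\section{Proof of Theorems~\ref{main3} and~\ref{main4}}

As in the examples of \cite{M2,Sp,Som}, the isomorphisms below shift each coset of a subspace by a vector which depends nonlinearly on the coset. Let $v_1,\ldots,v_N$ span an $\F_p$-space $V$. Define $\pi:\F_p^N\to V$ by $\pi(z)=\sum z_iv_i$, and put $W=\ker\pi$. For every linear map $\lambda:V\to\F_p^N$ we have
\begin{equation}\label{eq:trace}
\sum_{i=1}^N\lambda(v_i)_i=\tr(\lambda\pi)=\tr(\pi\lambda).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main3}]
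Let $V=\F_p^2$ and $N=p+1$, and let $v_1,\ldots,v_N$ span the distinct lines through $0$. Let $q_1,\ldots,q_N$ be the prime divisors of $m$, put $C=\prod_i\F_{q_i}$, and choose $\zeta_i\in\F_{q_i}^\times$ of order $p$. Define $s:V\to\F_p^N$ by $s(tv_i)=te_i$, where $e_i$ is the $i$th standard basis vector, and let $\epsilon_i:V\to\F_p$ be the indicator function of $\langle v_i\rangle$. Then
\begin{equation}\label{eq:eps}
\pi s=\id,\qquad\big(s(x+v_i)-s(x)\big)_i=\epsilon_i(x)=\epsilon_i(x+v_i),\qquad\sum_i\epsilon_i(x)=1.
\end{equation}
Both $G=W\times V\times C$ and $G'=\F_p^N\times C$ are isomorphic to $C_p^{p+1}\times C_m$. For $1\leq i\leq N$, put
\begin{align*}
S_i&=\{(w,v_i,y)\in G:\ y_i=\zeta_i^{w_i}\},&S_0&=\Big\{\big(0,0,(\zeta_j^{c_j})_j\big):\ \sum c_j=0\Big\},\\
S_i'&=\{(z,y)\in G':\ \pi(z)=v_i,\ y_i=\zeta_i^{z_i}\},&S_0'&=\Big\{\big(0,(\zeta_j^{c_j})_j\big):\ \sum c_j=1\Big\},
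\end{align*}
where $c_j\in\F_p$. By Eq.~\eqref{eq:eps}, the bijection
$$
(w,x,y)\mapsto\big(w+s(x),\,(\zeta_j^{\epsilon_j(x)}y_j)_j\big)
$$
takes $\cay(G,S_i)$ to $\cay(G',S_i')$ for $0\leq i\leq N$. So the unions $S=\bigcup S_i$ and $S'=\bigcup S_i'$ define isomorphic Cayley digraphs.

Suppose that a group isomorphism $\varphi:G\to G'$ takes $S$ to $S'$. Then $\varphi(S_0)=S_0'$, since these are the intersections of $S$ and $S'$ with $C$. Hence $\varphi$ multiplies each $y_j$ by some $\zeta_j^{c_j}$, where $\sum c_j=1$. Define $\lambda$ by $\varphi(0,x,0)=(\lambda(x),0)$. The elements of $S$ with $p$-part $(0,v_i)$ form a coset of $\prod_{j\neq i}\F_{q_j}$, so their images must lie in $S_i'$. Thus $\pi\lambda(v_i)=v_i$ and $\lambda(v_i)_i=c_i$. Now Eq.~\eqref{eq:trace} gives $1=\tr(\id_V)=2$ in $\F_p$, a contradiction.

The last statement follows because $C_2^3$, $C_3^4$ and the cyclic groups of square-free order are $\DCI$-groups.
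\end{proof}

The final proof starts from the known fact that the projective plane over $\F_p$ cannot be lifted modulo $p^2$. Von Staudt's construction of addition confines the obstruction to $O(\log p)$ points.

\begin{proof}[Proof of Theorem~\ref{main4}]
The binary expansion of $p$ gives a sequence $1,\ldots,p$ of at most $2\lfloor\log_2p\rfloor+1$ integers, in which each term after the first is the sum of two, possibly equal, earlier terms. Let $\mathcal{C}\subseteq\F_p$ be the set of their residues. Let $V=\F_p^3$, and let $v_1,\ldots,v_N$ be the vectors
$$
(1,0,0),\qquad(t,1,0),\quad(t,0,1),\quad(t,1,1)\qquad(t\in\mathcal{C}).
$$
Then $7\leq N\leq6\lfloor\log_2p\rfloor+4$, and $2(N+1)<p$ because $p\geq83$. For each $2$-dimensional subspace $H$ of $V$, fix a linear form $u_H$ with kernel $H$.

We claim that the $v_i$ and the $u_H$ cannot be lifted to $\Z/p^2\Z$ so that all relations $u_H(v_i)=0$ are preserved. Suppose they can. Any two lifted vectors from $H$ form a basis of the kernel of the lifted form. So after a change of basis and a rescaling, both trivial modulo $p$, the lifted vectors are $(1,0,0)$, $(a_t,1,0)$, $(b_t,0,1)$ and $(c_t,1,1)$, where $a_0=b_0=c_0=0$. For the same reason, $c_{s+t}=a_s+b_t$ whenever $s,t,s+t\in\mathcal{C}$. Hence $a_t=b_t=c_t$, and following the sequence we obtain $0=c_0=pc_1$. This is impossible, since $c_1\equiv1\pmod p$.

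Choose any integer lifts $\tilde v_i$ and $\tilde u_H$. By the claim, the linear system
$$
u_H(x_i)+r_H(v_i)=-\tilde u_H(\tilde v_i)/p\qquad(v_i\in H)
$$
in unknown vectors $x_i$ and linear forms $r_H$ has no solution over $\F_p$. So there are integers $\omega_{iH}$, equal to zero unless $v_i\in H$, such that modulo $p$,
$$
\sum_H\omega_{iH}\tilde u_H\equiv0,\qquad\sum_i\omega_{iH}\tilde v_i\equiv0,\qquad\frac1p\sum_{i,H}\omega_{iH}\tilde u_H(\tilde v_i)\not\equiv0.
$$
Let $[t]\in\{0,\ldots,p-1\}$ represent $t\in\F_p$, and define $F:V\to\F_p^N$ by
$$
F(x)_i=\frac1p\sum_H\omega_{iH}[u_H(x)]\pmod p.
$$
Then $F(x+v_i)_i=F(x)_i$. Moreover, $\pi F(x)=\sum_Hu_H(x)z_H$, where $z_H$ is the reduction of $\frac1p\sum_i\omega_{iH}\tilde v_i$. So $\theta=\pi F$ is linear, and $\tr\theta=\sum_Hu_H(z_H)\neq0$.

Choose a linear map $\lambda:V\to\F_p^N$ with $\pi\lambda=\theta$, and let $P=W\times V\cong C_p^N$. The permutation $f_0(w,x)=(w+\lambda(x)-F(x),\,x)$ takes $\cay(P,S_i)$ to $\cay(P,S_i')$ for each $i$, where
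$$
S_i=\{(w,v_i):w_i=0\},\qquad S_i'=\{(w,v_i):w_i=\lambda(v_i)_i\}.
$$
No linear map takes $S_i$ to $S_i'$ for all $i$. Indeed, the $W$-component of its restriction to $V$ would be a linear map $\lambda':V\to W$ with $\lambda'(v_i)_i=\lambda(v_i)_i$, and Eq.~\eqref{eq:trace} would give $0=\tr\theta$.

It remains to combine these sets into one graph. In $P\times\F_p$, put
$$
D=\big((P\setminus\{0\})\times\{0\}\big)\cup\bigcup_{i=1}^N\big(S_i\times\{i\}\big)\cup\{(0,N+1)\},\qquad S=D\cup(-D),
$$
and define $S'$ in the same way from the sets $S_i'$. The map $f_0\times\id$ is an isomorphism between the Cayley graphs of $S$ and $S'$. Suppose that $\varphi(S)=S'$ for an automorphism $\varphi$. As $P$ is the only hyperplane in $S\cup\{0\}$ and in $S'\cup\{0\}$, we have $\varphi(P)=P$. The only $P$-cosets meeting $S$, or $S'$, in exactly one element are those of $\pm(0,N+1)$. Replacing $\varphi$ by $-\varphi$ if necessary, we find that $\varphi$ fixes $(0,1)$. Then $\varphi(S_i)=S_i'$ for all $i$, which is impossible. So $C_p^{N+1}$ is not a $\CI$-group, and neither is any group containing it.
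\end{proof}

\end{document}
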